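# Higher equations of motion and boundary BPZ equations of all orders in Liouville theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the action of every Belavin–Polyakov–Zamolodchikov (BPZ) operator $D_{r,s}$ on probabilistic Liouville correlation functions, for all $\gamma\in(0,2)$. On the half-plane with positive bulk cosmological constant, we prove the boundary higher equations of motion at all levels. This gives the boundary BPZ equations of all orders, with a sharp condition on the boundary cosmological constants. On the sphere, we prove Zamolodchikov's higher equations of motion at all levels.

## 1. Introduction

### 1.1 Previous results

Kupiainen, Rhodes and Vargas [KRV1] proved the level-two BPZ equations on the sphere. Zhu [Zh] proved the equations of type $(1,r)$, and those of type $(r,1)$ for $\gamma^2>2(r-2)/(r-1)$. He also proved both families on the half-plane when the bulk cosmological constant $\mu$ is zero. Baverez and Wu [BW1] showed that all singular vectors vanish in the degenerate bulk modules. The resulting $(r,s)$ equations on the sphere appear in [W, Corollary 5.5].

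On the half-plane with $\mu>0$, Ang [An] proved the level-two BPZ equations under a relation between the boundary cosmological constants.

The *higher equations of motion* are inhomogeneous refinements of the BPZ equations. They were predicted by Zamolodchikov [Za] in the bulk and by Belavin and Belavin [BB] on the boundary. Level two was treated by Baverez and Wu [BW2] and by Cerclé [Ce], who lists the boundary BPZ equations of general order as a further problem. To our knowledge, neither these BPZ equations with $\mu>0$ nor the higher equations of motion had been proved beyond level two. We prove both for all $(r,s)$.

### 1.2 Setting

Let $\gamma=2b\in(0,2)$, $Q=b+1/b$ and $\mu>0$. We treat two cases together:

- $d=1$: the upper half-plane, with a distinguished point $t\in\mathbb R$;
- $d=2$: the sphere, with a distinguished point $t\in\mathbb C$.

Put $|x|_+=\max(|x|,1)$. Let $X$ be the Gaussian free field with covariance
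$$G(x,y)=\log\frac{|x|_+^2|y|_+^2}{|x-y||x-\bar y|}\quad(d=1),\qquad G(x,y)=\log\frac{|x|_+|y|_+}{|x-y|}\quad(d=2).$$
A field $\psi$ has area measure $\mathsf A=\lim\varepsilon^{\gamma^2/2}e^{\gamma\psi_\varepsilon}\mathrm d^2y$ and boundary length measure $\mathsf L=\lim\varepsilon^{b^2}e^{b\psi_\varepsilon}\mathrm dy$, defined with circle and semicircle averages. We set $\mathsf L=0$ if $d=2$. The potential is
$$U(\psi)=\int\mu\,\mathrm d\mathsf A+\int\mu_\partial\,\mathrm d\mathsf L .$$
Here $\operatorname{Re}\mu_\partial\ge0$, and $\mu_\partial$ is constant on each interval of $\mathbb R$ cut out by the boundary insertions.

A bulk insertion $V_\alpha$ has weight $\alpha$ and charge $\alpha$. A boundary insertion $B_\beta$ has weight $\beta$ and charge $\beta/2$. The correlation function of charges $e_j$ at distinct points $z_j$ is [DKRV, HRV]
$$\mathcal Z\int_{\mathbb R}e^{\varsigma c}\,\mathbb E\big[e^{-U(X+c+H)}\big]\mathrm dc,\tag{1}$$
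where
$$H=\sum_je_jG(\cdot,z_j)-2Q\log|\cdot|_+,\qquad \varsigma=\sum_je_j-dQ,$$
$$\mathcal Z=\prod_{i<j}e^{e_ie_jG(z_i,z_j)}\prod_je^{e_j^2G^{\rm reg}(z_j)/2}|z_j|_+^{-2Qe_j},$$
and $G^{\rm reg}(z)$ is the finite part of $\operatorname{Var}X_\varepsilon(z)$. We always assume the Seiberg bounds: $\varsigma>0$, and all weights are less than $Q$. Correlations are covariant under translations and dilations.

Write $O_p=B_{Q-p}$ if $d=1$ and $O_p=V_{Q-p}$ if $d=2$. Its conformal dimension is $\Delta(p)=(Q^2-p^2)/4$. Let $\mathbf V$ denote a product of other insertions. Define
$$L_{-1}=\partial_t,\qquad L_{-n}=\sum_w\Big(-\frac{\partial_w}{(w-t)^{n-1}}+\frac{(n-1)\Delta_w}{(w-t)^n}\Big)\quad(n\ge2).$$
The sum runs over the points of $\mathbf V$ and, if $d=1$, also over the conjugates of its bulk points. A point of weight $\alpha$ has $\Delta_w=\Delta(Q-\alpha)$. These operators represent the negative part $\mathfrak n_-$ of the Virasoro algebra.

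For integers $r,s\ge1$ put
$$p_{r,s}=s/b+rb,\qquad q_{r,s}=s/b-rb,\qquad \alpha_{r,s}=Q-p_{r,s}.$$
Let $D_{r,s}=L_{-1}^{rs}+\cdots\in U(\mathfrak n_-)$ be the element giving the level-$rs$ singular vector in the Verma module of weight $\Delta(p_{r,s})$ and central charge $c_L=1+6Q^2$. For $r=1$ or $s=1$ it is a multiple of the Benoit–Saint-Aubin operator used in [Zh].

### 1.3 Results

Let $\ell(x)=\Gamma(x)/\Gamma(1-x)$ and $J_r=\{1-r,3-r,\dots,r-1\}$, and put
$$\lambda=(\pi\mu\,\ell(b^2))^{1/(2b)},\qquad \Lambda_{r,s}=(r-1)!\,(s-1)!\prod_{j=1}^{r-1}\prod_{l=1}^{s-1}\Big(\frac{l^2}{b^2}-j^2b^2\Big).$$

**Constants for $d=1$.** Write each boundary cosmological constant as
$$\mu_\bullet=\sqrt{\mu/\sin\pi b^2}\,\cos\theta_\bullet=\pi^{-1}\lambda^b\,\Gamma(1-b^2)\cos\theta_\bullet,\qquad|\operatorname{Re}\theta_\bullet|\le\pi/2 .$$
Let $\mu_L,\mu_R$ be the values to the left and right of $t$. Set
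$$\Pi_{r,s}=\prod_{k\in J_r}\big(\cos\theta_L+(-1)^s\cos(\theta_R+\pi kb^2)\big),$$
$$\tilde\Pi_{r,s}=\prod_{l\in J_s}\Big(\cos\frac{\theta_L}{b^2}+(-1)^r\cos\frac{\theta_R+\pi l}{b^2}\Big),$$
$$K_{r,s}=\frac{(-1)^{rs}b^{2r-2s}\lambda^{rb}\Lambda_{r,s}\Gamma(s-rb^2)}{\pi\prod_{j=1}^{r-1}\sin\pi jb^2}\,\Pi_{r,s},$$
$$\tilde K_{r,s}=\frac{(-1)^{r+s+1}b^{2r-2s}\lambda^{s/b}\Lambda_{r,s}\Gamma(r-s/b^2)}{\pi\prod_{l=1}^{s-1}\sin(\pi l/b^2)}\,\tilde\Pi_{r,s}.$$

**Constants for $d=2$.**
$$K_{r,s}=(-1)^{r+s}b^{4r-4s+1}\lambda^{2rb}\Lambda_{r,s}^2\,\ell(s-rb^2),$$
$$\tilde K_{r,s}=(-1)^{r+s}b^{4r-4s-1}\lambda^{2s/b}\Lambda_{r,s}^2\,\ell(r-s/b^2).$$

In both cases, with $q=q_{r,s}$, define
$$\mathcal R_{r,s}=\begin{cases}K_{r,s}\langle O_q(t)\mathbf V\rangle,& rb^2<s,\\ \tilde K_{r,s}\langle O_{-q}(t)\mathbf V\rangle,& rb^2>s,\\ K^*_{r,s}\lim_{p\downarrow0}p^{-1}\langle O_p(t)\mathbf V\rangle,& rb^2=s.\end{cases}$$
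Here $K^*_{r,s}$ is $K_{r,s}$ with $\Gamma(s-rb^2)$, respectively $\ell(s-rb^2)$, replaced by $1/b$. For $d=1$, in each of these ranges of $b$, the vanishing sines correspond one-to-one to the vanishing factors of $\Lambda_{r,s}$. Their quotient is defined by continuity in $b$ and is nonzero.

The identities below hold as distributions in the positions of the insertions.

**Theorem 1 (half-plane).** For all $\gamma\in(0,2)$, $r,s\ge1$, $\mu>0$ and $\operatorname{Re}\mu_\partial\ge0$,
$$D_{r,s}\langle B_{\alpha_{r,s}}(t)\mathbf V\rangle=\mathcal R_{r,s}.$$

**Corollary 2 (boundary BPZ equations).** We have $D_{r,s}\langle B_{\alpha_{r,s}}(t)\mathbf V\rangle=0$ if, for some choice of sign,
$$\pm\theta_L-\theta_R\in\pi(b^2J_r+J_s).\tag{2}$$
If $\mu_\partial$ is real, this condition is also necessary.

For example, when $r$ and $s$ are odd, (2) holds whenever $\mu_L=\mu_R$.

**Theorem 3 (sphere).** For all $\gamma\in(0,2)$ and $r,s\ge1$, the operator $D_{r,s}$ and its complex conjugate $\bar D_{r,s}$ annihilate $\langle V_{\alpha_{r,s}}(t)\mathbf V\rangle$, and
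$$D_{r,s}\bar D_{r,s}\,\partial_\alpha\langle V_\alpha(t)\mathbf V\rangle\big|_{\alpha=\alpha_{r,s}}=\mathcal R_{r,s}.$$

The first assertion of Theorem 3 is known, and we include it because the induction uses it. The displayed identity is the new part.

**Comparison at level two.** For $(1,2)$, and for $(2,1)$ with $\gamma<\sqrt2$, Theorem 1 gives the constants of [Ce]. For $(2,1)$ with $\gamma>\sqrt2$, the arXiv version of [Ce] states that the right side vanishes for all $\mu_L,\mu_R$. Theorem 1 contradicts that statement, which we do not use. Our nonzero term comes from reflection, as in Proposition 9(b).

Here is an independent check, not needed for the proofs. Take $\mu_\partial=0$ and $\alpha$ slightly below $Q-b/2$. The analytically continued function $\langle B_{-b}(t)V_\alpha(z)\rangle$ is a nonzero Gamma factor times a positive chaos moment. By conformal covariance, $D_{2,1}$ multiplies it by $b^2((Q-\alpha)^2-b^2/4)\neq0$ at $(t,z)=(0,i)$. So an identically zero right side is incompatible with continuation in the weights.

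**Method.** We induct on $(r,s)$ by fusing with a level-two insertion. Fusion of singular vectors goes back to [BDIZ] and was used for SLE by Dubédat [Du]. We apply it to inhomogeneous equations, which requires the exact fusion constant. The induction is arranged so that at most two terms of the operator product expansion are ever needed. Our treatment of reflection builds on ideas of [KRV2].

## 2. Results used from the literature

Throughout, $\chi\in\{b,1/b\}$. The insertion $O_{Q+\chi}$ has weight $-\chi$ and dimension $h=-\frac12-\frac34\chi^2$.

**(A) Verma modules** (Feigin–Fuchs; see [IK]). The coefficients of $D_{r,s}$ are Laurent polynomials in $b^2$. If $b^2\notin\mathbb Q$, the Verma module of weight $\Delta(p_{r,s})$ has exactly one nonzero proper submodule. It is generated by the singular vector and is an irreducible Verma module of weight $\Delta(p_{r,s})+rs=\Delta(q_{r,s})$.

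**(B) Level two** ([KRV1] for $d=2$; [An, §1.6] for $d=1$). We have
$$(\chi^{-2}L_{-1}^2+L_{-2})\langle O_{Q+\chi}(t)\mathbf V\rangle=0.$$
For $d=1$ this holds provided $\operatorname{Re}\mu_\partial\ge0$ and the parameters $\theta$ on the two sides of $t$ differ by $\pi b\chi$. For $d=2$ the conjugate equation holds too.

**(C) Path decomposition** ([Wi]; see [KRV2, §3]). Write $X(e^{-\tau+i\varphi})=Z_\tau+Y(\tau,\varphi)$. Then $Z$ is a two-sided Brownian motion with variance $2|\tau|/d$. The field $Y$ is independent of $Z$ and stationary in $\tau$. It is mixing because its covariance decays.

For $p>0$, the maximum $M$ of $(Z_\tau-p\tau)_{\tau\ge0}$ is exponential with rate $dp$. Given $M$, the path has drift $+p$ until it hits $M$. Seen from its maximum, the path is $(M+\mathcal B_\tau)_{\tau\ge-\tau_M}$. Here $\mathcal B$ is independent of $M$, and its two halves are independent copies of $Z_\tau-p\tau$ conditioned to stay negative. Also $\tau_M=\sup\{\tau:\mathcal B_{-\tau}=-M\}$.

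**(D) Reflection coefficients** ([KRV2] for $d=2$; [ARSZ, Theorem 1.3] for $d=1$). Let $U^{\rm cyl}$ be the potential on the cylinder if $d=2$, and on the strip with boundary parameters $\theta_1,\theta_2$ if $d=1$. For $0<p<b$,
$$d\,p\int_{\mathbb R}e^{-dpm}\,\mathbb E\big[e^{-U^{\rm cyl}(m+\mathcal B+Y)}-1\big]\mathrm dm=R(p),\tag{3}$$
where
$$R(p)=-\lambda^{2p}\frac{\Gamma(-bp)\Gamma(-p/b)}{\Gamma(bp)\Gamma(p/b)}\qquad(d=2),$$
$$R(p)=\lambda^pb^{p(1/b-b)}\frac{\Gamma_b(-p)}{\Gamma_b(p)}\prod_{\pm,\pm}S_b\Big(\frac{Q+p}2+\frac{\pm\theta_1\pm\theta_2}{2\pi b}\Big)\qquad(d=1).$$
The double Gamma function $\Gamma_b$ has a simple pole at $0$, and $S_b(x)=\Gamma_b(x)/\Gamma_b(Q-x)$. They satisfy
$$\Gamma_b(x+\chi)=\frac{\sqrt{2\pi}\,\chi^{\chi x-1/2}}{\Gamma(\chi x)}\Gamma_b(x),\qquad S_b(x+\chi)=2\sin(\pi\chi x)S_b(x).$$
We use these formulas to define $R$ for all $p$, so that $R(p)R(-p)=1$. In [ARSZ] the boundary constants are positive. The bound (12) below extends (3) to $|\operatorname{Re}\theta_i|\le\pi/2$, by holomorphy and continuity.

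We also use standard facts about multiplicative chaos [RV]: Girsanov's formula, the coordinate change rule, finiteness of negative moments, and finiteness of local moments of order less than $1/b^2$ for $\mathsf L$ and, away from $\mathbb R$ when $d=1$, for $\mathsf A$. Chaos measures are continuous in probability in $\gamma$ [JSW].

## 3. Fusion of singular vectors

Let $\vartheta=u\partial_u$. For real $p$ with $\chi p\notin\mathbb Z$, put $\nu_p=\chi(Q-p)/2$. Then $\nu_p=\Delta(p+\chi)-\Delta(p)-h$. Define
$$P(\vartheta)=\chi^{-2}\vartheta(\vartheta-1)-\vartheta+\Delta(p)=\chi^{-2}(\vartheta-\nu_p)(\vartheta-\nu_{-p}),$$
$$E_p=P(\vartheta)+\sum_{n\ge1}u^nL_{-n}.$$
For $k\ge1$ we have $P(\nu_p+k)=\chi^{-2}k(k-\chi p)\ne0$. Hence there is a unique formal series
$$W_p=u^{\nu_p}\sum_{k\ge0}u^kw_k,\qquad w_0=1,\qquad E_pW_p=0,$$
with $w_k\in U(\mathfrak n_-)$ of degree $k$.

On series with coefficients in a Virasoro module, the operators
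$$\hat L_n=L_n-u^n(\vartheta+(n+1)h)$$
satisfy the Virasoro relations with the same central charge. For $D\in U(\mathfrak n_-)$, let $\hat D$ be obtained by replacing each $L_{-n}$ by $\hat L_{-n}$.

**Lemma 4.** Let $v$ be a highest-weight vector of weight $\Delta(p+\chi)$ and central charge $c_L$. Then $w=W_pv$ satisfies $\hat L_0w=\Delta(p)w$ and $\hat L_nw=0$ for $n\ge1$.

*Proof.* The first claim follows from the formula for $\nu_p$. Write $\Delta=\Delta(p)$, $T=\sum u^nL_{-n}$ and $T'=[\vartheta,T]$. The Virasoro relations give
$$[L_1,T]=u(2L_0+T'+2T),\qquad[L_2,T]=3uL_1+u^2(4L_0+c_L/2+T'+4T).$$
The values of $h$ and $c_L=13+6\chi^2+6\chi^{-2}$ give
$$(P(\vartheta+1)-P(\vartheta))(\vartheta+2h)=2P(\vartheta)-2(\vartheta+h+\Delta),$$
$$(P(\vartheta+2)-P(\vartheta))(\vartheta+3h)=4P(\vartheta)-7\vartheta-10h-4\Delta-c_L/2.$$
Therefore
$$[\hat L_1,E_p]=2uE_p+2u(\hat L_0-\Delta),$$
$$[\hat L_2,E_p]=4u^2E_p+3u\hat L_1+4u^2(\hat L_0-\Delta).$$
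So $E_p\hat L_1w=0$. The series $\hat L_1w$ contains only powers $u^{\nu_p+k}$ with $k\ge1$, and $P(\nu_p+k)\ne0$ for these, so it vanishes. The same argument then gives $\hat L_2w=0$. These two operators generate all $\hat L_n$ with $n\ge1$. ∎

A *step* from $(r,s)$ is one of the following:
$$\chi=b:\quad(r',s')=(r+1,s),\quad\hat q=-q_{r,s};$$
$$\chi=1/b:\quad(r',s')=(r,s+1),\quad\hat q=q_{r,s}.$$
With $p=p_{r,s}$, in both cases
$$p+\chi=p_{r',s'},\qquad\nu_{\hat q}=\nu_p+r's'-rs,\qquad\Delta(\hat q+\chi)=\Delta(q_{r',s'}).$$

**Proposition 5.** If $b^2\notin\mathbb Q$, then $\hat D_{r,s}W_p=\kappa\,W_{\hat q}D_{r',s'}$, where
$$\kappa=(-\chi^2)^{r's'-rs}\,\frac{\Gamma(1-\chi p)}{\Gamma(1-\chi\hat q)}\ne0.\tag{4}$$

*Proof.* Let $v$ generate the Verma module $\mathcal M$ of weight $\Delta(p+\chi)$. Let $\mathcal N$ be the submodule generated by $D_{r',s'}v$. Write
$$y=\hat D_{r,s}W_pv=\sum_{k\ge0}u^{\nu_p-rs+k}y_k,$$
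where $y_k$ has level $k$. By Lemma 4, $\hat L_ny=0$ for $n\ge1$. The lowest nonzero coefficient of any series with this property is killed by all $L_n$, $n\ge1$.

We first show that $y_0=0$. On level-zero components, $\hat L_{-n}$ sends $u^{\nu_p-k}v$ to
$$(k-\nu_p+(n-1)h)\,u^{\nu_p-k-n}v.$$
Let $v'$ generate the Verma module of weight $\Delta(p)$, and let $w'_k$ be the coefficients of $W_{-p-\chi}v'$. Since $\nu_{-p-\chi}=-\nu_p-2h$, Lemma 4 gives
$$L_nw'_{k+n}=(k-\nu_p+(n-1)h)\,w'_k .$$
The factors in the two displays agree. Hence $y_0=(D_{r,s}v',w'_{rs})\,v$, where $(\cdot,\cdot)$ is the Shapovalov form. This is zero because $D_{r,s}v'$ is singular.

The quotient $\mathcal M/\mathcal N$ is irreducible, so it has no singular vector of positive level. The image of $y$ in this quotient therefore vanishes. Thus $y$ has coefficients in $\mathcal N$ and begins with $\kappa u^{\nu_{\hat q}}D_{r',s'}v$ for some scalar $\kappa$. By Lemma 4, the same reasoning applies to $y-\kappa W_{\hat q}D_{r',s'}v$ in the irreducible module $\mathcal N$. So this difference is zero. Since $\mathcal M$ is free over $U(\mathfrak n_-)$, the identity follows.

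To compute $\kappa$, apply the character of $\mathfrak n_-$ given by $L_{-1}\mapsto-\chi^{-2}$ and $L_{-n}\mapsto0$ for $n\ge2$. The equation $E_pW_p=0$ becomes a modified Bessel equation, and $W_p$ becomes
$$f_p(u)=\Gamma(1-\chi p)\,u^{\chi Q/2}I_{-\chi p}(2\sqrt u).$$
As $u\to+\infty$, we have $f_p^{(j)}/f_p=O(u^{-j/2})$. Hence $\hat D_{r,s}f_p\sim(-\chi^{-2})^{rs}f_p$. The right side of the identity becomes $\kappa(-\chi^{-2})^{r's'}f_{\hat q}$. Since $I_{-\chi p}/I_{-\chi\hat q}\to1$, we obtain (4). ∎

## 4. Frobenius expansions for distributions

Let $\Omega$ be a relatively compact open set of configurations of $t$ and the points of $\mathbf V$. Place one more insertion $O_{Q+\chi}$ at $t+u$. Here $u\in\mathbb U$, where $\mathbb U=(0,\infty)$ if $d=1$ and $\mathbb U=\mathbb C\setminus\{0\}$ if $d=2$.

Say that a distribution $f$, defined for small $|u|$, is $\mathcal O(|u|^a)$ if $\varepsilon^{-a}f(\varepsilon u,\cdot)$ is bounded in $\mathcal D'(\mathbb U\times\Omega)$ as $\varepsilon\to0$. This property is preserved by $\vartheta$, by $\bar\vartheta$ and by derivatives in $\Omega$. By Banach–Steinhaus, it is also preserved by multiplication by functions smooth up to $u=0$.

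Let $\mathcal A$ be the separated completion of the union of these spaces, for the filtration by $a$. Smooth coefficients act on $\mathcal A$ through their Taylor series in $u$. Formal series of single-valued terms $u^x\bar u^y(\log|u|)^jC$, with $C\in\mathcal D'(\Omega)$ and $x+y\to\infty$, belong to $\mathcal A$ (omit $\bar u$ if $d=1$). Such a series is zero only if all its coefficients are zero.

Put $\mathbf W_p=W_p$ if $d=1$ and $\mathbf W_p=W_p\bar W_p$ if $d=2$. For $d=2$, barred and unbarred operators commute.

**Lemma 6.** Suppose $\chi p\notin\mathbb Z$. Let $f\in\mathcal A$ satisfy $E_pf=0$, and also $\bar E_pf=0$ if $d=2$. Then
$$f=\mathbf W_pC_++\mathbf W_{-p}C_-$$
for unique $C_\pm\in\mathcal D'(\Omega)$.

*Proof.* Suppose $f=\mathcal O(|u|^a)$, and represent it by a distribution modulo $\mathcal O(|u|^{a+1})$. Then $P(\vartheta)f=\mathcal O(|u|^{a+1})$, and likewise for $P(\bar\vartheta)f$ if $d=2$.

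Dilations are generated by $\vartheta$ if $d=1$ and by $\vartheta+\bar\vartheta$ if $d=2$. In the second case, let $\sigma$ range over the three distinct sums $\nu_{\pm p}+\nu_{\pm p}$. Since $P$ has simple roots, $\prod_\sigma(\vartheta+\bar\vartheta-\sigma)$ lies in the ideal generated by $P(\vartheta)$ and $P(\bar\vartheta)$.

Thus, for every test function $\phi$, the function $\varepsilon\mapsto\langle f(\varepsilon\,\cdot),\phi\rangle$ solves an Euler equation with simple real roots and right side $O(\varepsilon^{a+1})$. Choose $a'\in(a+\frac12,a+1)$ that is not a root. Variation of constants gives
$$\langle f(\varepsilon\,\cdot),\phi\rangle=\sum_{a\le\sigma<a'}c_\sigma(\phi)\,\varepsilon^\sigma+O(\varepsilon^{a'}),$$
where $\sigma$ runs over the roots.

Each $c_\sigma$ is a limit of distributions, hence a distribution. It is homogeneous of degree $\sigma$. Comparing degrees shows that it is killed by $P(\vartheta)$, and by $P(\bar\vartheta)$ if $d=2$. So it is a sum of terms $|u|^{d\nu_{\pm p}}C$. For $d=2$, the mixed terms $u^{\nu_{\pm p}}\bar u^{\nu_{\mp p}}C$ cannot occur, because they are not single-valued.

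Subtract the corresponding solutions $\mathbf W_{\pm p}C$ and repeat with $a'$ in place of $a$. Once $a$ exceeds all the roots, nothing more is subtracted. The remainder then has arbitrarily high order, so it is zero in $\mathcal A$. Uniqueness follows by comparing coefficients. ∎

## 5. Two terms of the operator product expansion

By covariance, take $t=0$ and all points of $\mathbf V$ in $\{|z|>2\}$. The contribution of $\mathbf V$ to $H$ is then smooth on the unit disc and vanishes at $0$.

With weights $\beta_1$ at $0$ and $\beta_2$ at $u$, the correlation (1) has the form
$$|u|^{-d\beta_1\beta_2/2}\,\mathcal Z(u)\,\Phi(u),\tag{5}$$
where $\Phi$ is the integral over $c$, and $\mathcal Z(u)$ is smooth and positive near $u=0$. The number $\mathcal Z(0)$ is the prefactor of $\langle O_p(0)\mathbf V\rangle$ for every $p$. Put $\Psi(p)=\langle O_p(0)\mathbf V\rangle/\mathcal Z(0)$.

### 5.1 Scaling and continuity

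Let $\mathsf N$ stand for $\mathsf A$ or $\mathsf L$, and put $e_{\mathsf A}=\gamma$, $e_{\mathsf L}=b$. For $k\ge0$, let $\mathsf N_k$ be the mass of $\{2^{-k-1}<|y|\le2^{-k}\}$. Let $\mathsf N_{-1}$ be the mass of $\{|y|>1\}$.

With an insertion $O_p$ at $0$, scaling gives, up to bounded deterministic factors,
$$\mathsf N_k\asymp e^{e_{\mathsf N}(c+Z_\tau-p\tau)}\,\mathsf N'_k,\qquad\tau=k\log2,\tag{6}$$
where the law of $(\mathsf A'_k,\mathsf L'_k)$ does not depend on $k$.

The variable $\mathsf N'_k$ has a finite moment of order $d\eta/e_{\mathsf N}$ for $0<\eta<\eta_*:=\min(2b,1/b)$. Only the area near $\mathbb R$ when $d=1$ needs an argument. There are $O(2^j)$ Whitney squares at height $2^{-j}$. By conditioning on a circle average and Jensen's inequality, the area of each has $(\eta/\gamma)$-th moment $O(2^{-j\eta(Q-\eta)})$. For $b<\eta<\eta_*$ we have $\eta(Q-\eta)>1$, so subadditivity proves the claim. Smaller $\eta$ follow.

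**Lemma 7.**

(a) Correlations are jointly continuous in $\gamma$, the weights, the points and $\mu_\partial$. They are holomorphic in each boundary constant on the open right half-plane.

(b) If $\beta_1$, $\beta_2$ and $\beta_1+\beta_2$ are less than $Q$, then $\Phi(u)\to\Psi(Q-\beta_1-\beta_2)$ as $u\to0$.

(c) For $d=2$, the derivative in a weight $\beta_1\le0$ is jointly continuous. If also $\beta_2\le0$, the limit in (b) may be differentiated in $\beta_1$.

(d) As $(\gamma,p)\to(\gamma_0,0^+)$, the quantity $p^{-1}\Psi(p)$ converges. The limit is positive if $\mu_\partial$ is real.

All these limits hold with bounds that are locally uniform in the positions.

*Proof.* Negative moments of the area of a fixed ball give $\mathbb E|e^{-U}|\le C_j\min(1,e^{-jc})$ for every $j>0$, locally uniformly in the parameters. For (a) and (b), it therefore suffices to prove convergence of $U$ in probability.

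(a) Away from the insertions, from $\infty$ and, for half-plane area, from $\mathbb R$, this is continuity of chaos. Small neighbourhoods of these sets have uniformly small mass in probability, by (6), inversion and the Whitney bound. Holomorphy follows from the same domination.

(b) On $|y|>2|u|$, the densities converge and are dominated by a multiple of the limiting density. The masses of $|y|\le2|u|$ are tight multiples of $e^{e_{\mathsf N}(c+Z_T-(Q-\beta_1-\beta_2)T)}$, where $T=\log(1/|u|)$. They tend to zero.

(c) The integral over $c$ equals $\gamma^{-1}\Gamma(\varsigma/\gamma)\mathbb E[(\mu A)^{-\varsigma/\gamma}]$, where $A$ is the total area at $c=0$. The function $\log A$ is smooth and convex in $\beta_1$. So convergence of its values implies convergence of its derivative. The derivative is bounded by difference quotients of $\log A$, which have locally bounded moments of all orders. This gives uniform integrability.

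(d) By (C),
$$p^{-1}\Psi(p)=d\int_{\mathbb R}\int_0^\infty e^{\varsigma c-dpM}\,\mathbb E[e^{-U}\mid M]\,\mathrm dM\,\mathrm dc .$$
As $p\downarrow0$, the radial path before its maximum converges to Brownian motion stopped at $M$. After the maximum, $-\mathcal B$ has drift $p\coth(dpx/2)$ at position $x$. By comparison, it can be coupled to decrease to a three-dimensional Bessel process run at speed $2/d$. The limiting masses are finite, because that process eventually exceeds $\tau^{1/3}$. Hence $\mathbb E[e^{-U}\mid M]$ converges.

Now use negative moments of the area of a fixed ball and of the unit strip following the maximum. They bound $|\mathbb E[e^{-U}\mid M]|$ by $C_j\min(1,e^{-jc})\min(1,e^{-j(c+M)})$. Dominated convergence finishes the proof. ∎

### 5.2 Moment bounds

Consider the field with insertions $O_p(0)\mathbf V$. Write
$$\mathcal I[\,\cdot\,]=\int e^{\varsigma c}\,\mathbb E[\,\cdot\,]\,\mathrm dc,\qquad \Theta=e^{-c_0\mathsf A_{-1}},$$
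where $c_0>0$ is fixed.

**Lemma 8.** Let $0<\eta<\eta_*$ and $\xi<\eta(p-\eta)$. Let $\rho\ge1$, with $\rho<1/b^2$ if $\mathsf N=\mathsf L$. For $k\ge0$,
$$\mathcal I\big[\Theta\,\mathsf N_k^{d\eta/e_{\mathsf N}}\big]\le C2^{-kd\xi},\tag{7}$$
$$\mathcal I\big[\Theta\,e^{-c_0\mathsf A_k}\mathsf N_k^\rho\big]\le C2^{-kd\xi}\qquad\text{if }e_{\mathsf N}\rho\ge d\eta.\tag{8}$$
For $k=-1$, the left side of (8) is finite for every such $\rho$, with no condition involving $\eta$.

*Proof.* For (8), use $e^{-c_0\mathsf A_k}\le C\mathsf A_k^{-\rho'}$, where $e_{\mathsf N}\rho-\gamma\rho'=d\eta$. By (6), both integrands are then at most $C\Theta e^{d\eta(c+Z_\tau-p\tau)}$ times a variable that does not depend on $c$ and has a bounded moment of some order greater than $1$.

Integration in $c$ produces a negative power of the outer area, which has all moments. We also have $\mathbb Ee^{d\eta(Z_\tau-p\tau)}=e^{-d\eta(p-\eta)\tau}$, and $(\mathsf A'_k,\mathsf L'_k)$ is independent of $Z_\tau$. Hölder's inequality with an exponent close to $1$ gives (7) and (8).

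For $k=-1$ and $\mathsf N=\mathsf A$, use the boundedness of $x^\rho e^{-c_0x}$. For $\mathsf N=\mathsf L$, the length away from the boundary insertions, including near $\infty$, has moments of all orders less than $1/b^2$. Near each boundary insertion, apply (8) with small $\eta$ to annuli centred there, and sum by Minkowski's inequality. Recentring changes $X$ by a Gaussian constant, which Hölder's inequality absorbs. ∎

### 5.3 The expansion

Let $\Phi$ now correspond to $\langle O_p(0)O_{Q+\chi}(u)\mathbf V\rangle$. If $d=1$, let $\mu_L,\mu_M,\mu_R$ be the constants to the left of $0$, on $(0,u)$, and to the right of $u$. Assume
$$\theta_R=\theta_M+\pi b\chi.\tag{9}$$
Write $f^{\rm s}(u)=f(u)$ if $d=1$, and $f^{\rm s}(u)=\frac12(f(u)+f(-u))$ if $d=2$.

**Proposition 9.** Put $a=\chi p$. As $u\to0$, the quotient
$$|u|^{-da}\big(\Phi^{\rm s}(u)-\Psi(p+\chi)\big)$$
converges in the following two cases, with bounds that are locally uniform in the positions.

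(a) If $\chi=b$ and $b<p<1/b$, the limit is $S(p)\Psi(p-b)$, where
$$S(p)=\pi^{-1}b^2\lambda^b\,\Gamma(a-b^2)\Gamma(-a)\big(\cos\theta_L+\cos(\theta_R-\pi a)\big)\qquad(d=1),$$
$$S(p)=b^4\lambda^{2b}\ell(a-b^2)\ell(-a)\qquad(d=2).$$

(b) If $\chi\in\{b,1/b\}$ and $0<p<b$, the limit is $R(p)\Psi(\chi-p)$. For $d=1$, the parameters of $R$ are $\theta_L,\theta_M$.

*Proof.* **Common estimates.** Let $\mathsf A,\mathsf L,\mathcal I$ refer to the fused insertion $O_{p+\chi}(0)$, and let $U_0$ be its potential. Then $\Phi(u)=\mathcal I[e^{-U_u}]$. The potential $U_u$ is obtained by weighting $\mathsf N$ with $|1-u/y|^{\chi e_{\mathsf N}}$ and, if $d=1$, using $\mu_M$ on $(0,u)$.

In both cases $a<1$. Choose $\eta\in(b,\min(p,2b))$ in case (a), and $\eta\in(p,b)$ in case (b). Then
$$\eta(p+\chi-\eta)-a=(\eta-p)(\chi-\eta)>0.$$
Fix $\xi$ with $a<\xi<\min(1,\eta(p+\chi-\eta))$.

Choose $n$ with $2|u|\le2^{-n}<4|u|$. Call $\{|y|>2^{-n}\}$ *far* and its complement *near*. On the far region the area weights are bounded below. So, for a suitable $c_0$, every potential $U$ used below that includes the far region satisfies
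$$|e^{-U}|\le\Theta_n:=e^{-2c_0\mathsf A(\rm far)}.$$
If $\rho$ is admissible in (8) and $j\rho\ge d$, then
$$\mathcal I\Big[\Theta_n\Big(\int_{\rm far}|u/y|^j\mathrm d\mathsf N\Big)^\rho\Big]\le Cn^\rho\max_{-1\le k<n}(2^k|u|)^{j\rho}2^{-kd\xi}=o(|u|^{da}).\tag{10}$$

**Case (a).** On the near region the weights change by at most $C|u/y|^{be_{\mathsf N}}$. We have $b\eta<a<\xi$. So (7), summed by subadditivity or Minkowski's inequality, gives
$$\mathcal I\Big[\Theta\Big(\int_{\rm near}|u/y|^{be_{\mathsf N}}\mathrm d\mathsf N\Big)^{d\eta/e_{\mathsf N}}\Big]\le C|u|^{d\xi}.\tag{11}$$

If $d=1$, first replace the area weight by $1$. The far error is $o(u^a)$ by (10) with $j=\rho=1$. The near error is $o(u^a)$ by (11) and $\min(1,x)\le x^{\eta/\gamma}$.

Now let $\mathsf N=\mathsf L$ if $d=1$ and $\mathsf N=\mathsf A$ if $d=2$. The potential is $U_0+\zeta$, where
$$\zeta=\int\omega(y/u)\,\mathsf N(\mathrm dy),\qquad\omega(v)=m_1(v)|1-1/v|^{db^2}-m_0(v).$$
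For $d=2$, $m_0=m_1=\mu$. For $d=1$, $m_1$ equals $\mu_L,\mu_M,\mu_R$ on $(-\infty,0),(0,1),(1,\infty)$, and $m_0$ equals $\mu_L,\mu_R$ on the two half-lines.

Put $\rho=\eta/b\in(1,2)$ if $d=1$, and $\rho=2$ if $d=2$. Then
$$|e^{-U_0-\zeta}-(1-\zeta)e^{-U_0}|\le C\Theta_n\min(|\zeta|,|\zeta|^2)\le C\Theta_n\big(|\zeta_{\rm far}|^\rho+|\zeta_{\rm near}|^{\eta/b}\big).$$
By (10) and (11), this contributes $o(|u|^{da})$.

It remains to evaluate $-\mathcal I[\zeta^{\rm s}e^{-U_0}]$. Since $\omega^{\rm s}(v)=O(|v|^{-d})$ at infinity, the region $|y|>1$ contributes $O(|u|^d)$ by Lemma 8. By Girsanov's formula, the rest equals
$$-\int_{|y|<1}\omega^{\rm s}(y/u)\,|y|^{d(a-1)}\,\Xi(y)\,\mathrm d^dy .$$
Here $\Xi(y)$ is the $c$-integral with an extra insertion of weight $\gamma$ at $y$, times a smooth factor equal to $1$ at $0$. It is bounded. By Lemma 7(b), it tends to $\Psi(p-b)$ as $y\to0$.

Since $b^2<a<1$, the function $\omega^{\rm s}(v)|v|^{d(a-1)}$ is integrable. Substitute $y=uv$ and use dominated convergence. This proves (a) with
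$$S(p)=-\int\omega^{\rm s}(v)|v|^{d(a-1)}\mathrm d^dv .$$
These integrals are the analytic continuations in $a$ of the real and complex beta integrals. For $d=2$ we get
$$S(p)=-\pi\mu\,\ell(a-b^2)\ell(1+b^2)\ell(-a),$$
and $\ell(1+b^2)=-b^4\ell(b^2)$ gives the stated value. For $d=1$, with $\mathrm B$ the beta function,
$$\begin{aligned}S(p)&=-\mu_L\mathrm B(a-b^2,-a)-\mu_M\mathrm B(a-b^2,1+b^2)-\mu_R\mathrm B(1+b^2,-a)\\&=\frac{\Gamma(a-b^2)\Gamma(1+b^2)\Gamma(-a)}\pi\big(\mu_L\sin\pi b^2+\mu_M\sin\pi a-\mu_R\sin\pi(a-b^2)\big).\end{aligned}$$
By (9),
$$\cos\theta_M\sin\pi a-\cos\theta_R\sin\pi(a-b^2)=\sin(\pi b^2)\cos(\theta_R-\pi a),$$
which gives the stated value.

**Case (b).** Choose $\delta>0$ with $\delta\gamma\chi<d(\xi-a)$ and $\delta\chi<\chi-p$. Split $U_u=U^{\rm out}+U^{\rm in}$ at radius $|u|^{1+\delta}$.

*The outer part.* Remove the near region from both $U^{\rm out}$ and $U_0$. The weights there are at most $C|u|^{-\delta\gamma\chi}$. Since $d\eta/e_{\mathsf N}<1$, (7) bounds the error by
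$$C|u|^{-\delta\gamma\chi}\sum_{\mathsf N}\sum_{k\ge n}\mathcal I[\Theta\min(1,\mathsf N_k)]\le C|u|^{d\xi-\delta\gamma\chi}=o(|u|^{da}).$$
Keep the far region fixed and apply Taylor's formula in $u$, with remainder of order $d$. For $d=1$, use (10) with $(j,\rho)=(1,1)$. For $d=2$, symmetrization removes the linear term, and we use (10) with $(j,\rho)=(1,2)$ and $(2,1)$. We obtain
$$\mathcal I[e^{-U^{\rm out}}]^{\rm s}=\Psi(p+\chi)+o(|u|^{da}).$$

*The inner part.* It remains to study $\mathcal J=\mathcal I[e^{-U^{\rm out}}(e^{-U^{\rm in}}-1)]$. Put $T=\log(1/|u|)$ and $T'=(1+\delta)T$. In cylinder coordinates, the field on $\{\tau>T'\}$ is
$$c+Z_\tau-p\tau-\chi T+Y+o(1),$$
with a uniform deterministic $o(1)$. Let $x=c+Z_{T'}-pT'-\chi T$ be its initial radial height.

Apply (C) after time $T'$. The maximal height $m$ has density $d\,p\,e^{-dp(m-x)}\mathbf 1_{m>x}$. Moreover,
$$e^{dpx}=|u|^{da}\,e^{dpc}\,e^{dpZ_{T'}-dp^2T'},$$
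and the last factor is an exponential martingale. By Girsanov's theorem,
$$|u|^{-da}\mathcal J=d\,p\iint e^{(\varsigma+dp)c-dpm}\,\mathbb E'\big[\mathbf 1_{x<m}\,e^{-U^{\rm out}}(e^{-U^{\rm in}}-1)\big]\mathrm dm\,\mathrm dc .$$
Under $\mathbb E'$, the process $Z$ has extra drift $2p$ on $[0,T']$. The potential $U^{\rm in}$ is that of
$$m+\mathcal B_\tau+Y(T'+\tau_{m-x}+\tau,\cdot)+o(1)\quad\text{on }\{\tau>-\tau_{m-x}\}.$$

*Domination.* For the field $\mathcal B+Y$, the total mass of $\mathsf N$ has a finite moment of order $d\eta/e_{\mathsf N}<1$. To see this, use subadditivity over unit strips. The expectation of $\sup_{[j,j+1]}e^{d\eta\mathcal B}$ decays exponentially in $|j|$, because $\mathcal B\le0$ and each half is stochastically dominated by the unconditioned drifted motion. Hence
$$\mathbb E'\big[\mathbf 1_{x<m}|e^{-U^{\rm in}}-1|\big]+\mathbb E\big|e^{-U^{\rm cyl}(m+\mathcal B+Y)}-1\big|\le C\min(1,e^{d\eta m}).\tag{12}$$
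Choose $\rho\in(p/\eta,1)$. By Hölder's inequality, the expectation in the double integral is at most
$$C\,(\mathbb E\Theta)^{1-\rho}\min(1,e^{d\eta\rho m})$$
in absolute value. This is integrable against $e^{(\varsigma+dp)c-dpm}$.

*The limit for fixed $(c,m)$.* Under $\mathbb E'$, we have $x\to-\infty$ in probability, because $(1+\delta)p<\chi$. The extra drift turns $O_{p+\chi}$ into $O_{\chi-p}$ in the outer region.

As in Lemma 7(b), $U^{\rm out}$ converges in probability to the potential $U'$ of $O_{\chi-p}(0)\mathbf V$. Indeed, its near masses are bounded by tight multiples of $e^{e_{\mathsf N}(Z_T-(\chi-p-\delta\chi)T)}$, where $Z$ is now driftless, and these tend to zero.

Since $\tau_{m-x}\to\infty$, we may replace $U^{\rm in}$ by the potential on the whole cylinder or strip. Now condition on $Z$ and $\mathcal B$. We are left with the product of a fixed bounded function of $Y$ and a fixed bounded function of a translate of $Y$. The translation tends to infinity, so mixing applies. Since $Z$ and $\mathcal B$ are independent, the expectation converges to
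$$\mathbb E[e^{-U'}]\;\mathbb E\big[e^{-U^{\rm cyl}(m+\mathcal B+Y)}-1\big].$$
Finally, $\varsigma+dp$ is the exponent in (1) for $O_{\chi-p}(0)\mathbf V$. Integrating and using (3) proves (b). ∎

**Corollary 10.** Let $p>0$ with $\chi p\notin\mathbb Z$, and assume (9) if $d=1$. In $\mathcal A$,
$$F_p:=\langle O_p(t)O_{Q+\chi}(t+u)\mathbf V\rangle=\mathbf W_p\langle O_{p+\chi}(t)\mathbf V\rangle+\mathbf W_{-p}C_- .$$
In case (a) of Proposition 9, $C_-=S(p)\langle O_{p-b}(t)\mathbf V\rangle$. In case (b), $C_-=R(p)\langle O_{\chi-p}(t)\mathbf V\rangle$.

*Proof.* Write (B) at the point $t+u$ in the coordinates $(t,u)$, and expand its coefficients in $u$. The operator becomes
$$\chi^{-2}\partial_u^2+u^{-1}(L_{-1}-\partial_u)+\Delta(p)u^{-2}+\sum_{n\ge2}u^{n-2}L_{-n}=u^{-2}E_p .$$
So Lemma 6 applies. Lemma 7(b) identifies the leading coefficient.

When $a=\chi p<1$, divide the expansion by $|u|^{d\nu_p}\mathcal Z(u)$ and symmetrize. This gives
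$$\Phi^{\rm s}=\Psi(p+\chi)+|u|^{da}C_-/\mathcal Z(0)+\mathcal O(|u|^d).$$
The limits in Proposition 9 hold as distributions, by the locally uniform bounds. They identify $C_-$. ∎

## 6. Identities for the constants

In this section $b^2\notin\mathbb Q$, $q=q_{r,s}$ and $a=bq=s-rb^2$. For $d=1$, the constants with index $(r,s)$ and the coefficient $R$ are evaluated at $(\theta_L,\theta_M)$. Those with index $(r',s')$ are evaluated at $(\theta_L,\theta_R)$, subject to (9).

**Lemma 11.** With $\kappa$ as in (4):

(i) $K_{r,s}=\kappa^dK_{r,s+1}$ for $\chi=1/b$;

(ii) $\tilde K_{r,s}=\kappa^d\tilde K_{r+1,s}$ for $\chi=b$;

(iii) $K_{r,s}S(q)=\kappa^dK_{r+1,s}$ for $\chi=b$;

(iv) $K_{r,s}R(q)=\tilde K_{r,s}$.

*Proof.* Expanding the Gamma quotient in (4) gives
$$\kappa^{-1}=a\frac{\Lambda_{r+1,s}}{\Lambda_{r,s}}\quad(\chi=b),\qquad\kappa^{-1}=\frac{(-1)^ra}{b^2}\frac{\Lambda_{r,s+1}}{\Lambda_{r,s}}\quad(\chi=1/b).$$
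By (9), $\Pi_{r,s+1}=\Pi_{r,s}$ in (i), and $\tilde\Pi_{r+1,s}=\tilde\Pi_{r,s}$ in (ii). Both identities then follow from $\Gamma(x+1)=x\Gamma(x)$ and $\ell(x+1)=-x^2\ell(x)$.

For (iii), use
$$\frac{\Pi_{r+1,s}}{\Pi_{r,s}}=\cos\theta_L+\cos(\theta_R-\pi a),\qquad\Gamma(-a)=\frac{(-1)^s\pi}{a\Gamma(a)\sin\pi rb^2},\qquad\ell(-a)=\frac{-1}{a^2\ell(a)}.$$

For $d=2$, (iv) is the identity $\ell(bq)R(q)=b^{-2}\lambda^{2q}\ell(-q/b)$.

For $d=1$, let $y=(\theta_M\pm\theta_L)/(2\pi b)$ and $z=y+(Q-p_{r,s})/2$. Then
$$S_b\Big(\frac{Q+q}2+y\Big)S_b\Big(\frac{Q+q}2-y\Big)=\frac{S_b(z+s/b)}{S_b(z+rb)}=\frac{\prod_{l=0}^{s-1}2\sin\frac\pi b(z+l/b)}{\prod_{j=0}^{r-1}2\sin\pi b(z+jb)}.$$
Multiply over the two values of $y$ and convert products of sines to differences of cosines. The four $S_b$ factors in $R(q)$ give $2^{s-r}\tilde\Pi_{r,s}/\Pi_{r,s}$.

Next set
$$g(x)=b^{x(1/b-b)}\frac{\Gamma_b(-x)}{\Gamma_b(x)}\frac{\Gamma(bx)}{\Gamma(-x/b)}.$$
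We have $g(0)=b^{-2}$. The shift equations for $\Gamma_b$ give
$$g(x-b)=2\sin(\pi bx)\,g(x),\qquad g(x+1/b)=-\frac{g(x)}{2\sin(\pi x/b)}.$$
Combining them and letting $x\to0$ gives $g(q_{1,1})=1$. By induction,
$$g(q_{r,s})=(-1)^{(r-1)(s-1)}\frac{\prod_{j=1}^{r-1}2\sin\pi jb^2}{\prod_{l=1}^{s-1}2\sin(\pi l/b^2)}.$$
Therefore
$$R(q)=\lambda^qg(q)\frac{\Gamma(r-s/b^2)}{\Gamma(s-rb^2)}\,2^{s-r}\frac{\tilde\Pi_{r,s}}{\Pi_{r,s}}=\frac{\tilde K_{r,s}}{K_{r,s}}.\qquad∎$$

## 7. Proof of the main results

### Level one

Here $\alpha_{1,1}=0$, $D_{1,1}=\partial_t$ and $Q-q_{1,1}=\gamma$.

For $d=1$, the map $t\mapsto U$ is continuous and of bounded variation, with derivative $(\mu_L-\mu_R)\mathsf L(\mathrm dt)$. The chain rule and Girsanov's formula give
$$\partial_t\langle B_0(t)\mathbf V\rangle=(\mu_R-\mu_L)\langle B_\gamma(t)\mathbf V\rangle .$$
This is the claim, since $K_{1,1}=\mu_R-\mu_L$.

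For $d=2$, the function $\langle V_0(t)\mathbf V\rangle$ does not depend on $t$. By translation we may work in $|t|<1$. Differentiating (1) and using Girsanov's formula gives
$$\partial_\alpha\langle V_\alpha(t)\mathbf V\rangle\big|_{\alpha=0}=-\mu\gamma\int G(t,y)\langle V_\gamma(y)\mathbf V\rangle\,\mathrm d^2y+(\text{harmonic in }t).$$
Since $\partial_t\partial_{\bar t}G(t,y)=-\frac\pi2\delta_y$, applying $\partial_t\partial_{\bar t}$ gives $\pi\mu b\langle V_\gamma(t)\mathbf V\rangle$. This is the claim, since $K_{1,1}=\pi\mu b$.

### The inductive step

Let $b^2\notin\mathbb Q$. Suppose the theorem holds at $(r,s)$ for every $\mathbf V$. Put $p=p_{r,s}$ and $q=q_{r,s}$. We prove the theorem at

- $(r+1,s)$ if $q<1/b$, using $\chi=b$;
- $(r,s+1)$ if $q>-b$, using $\chi=1/b$.

Write $D=D_{r,s}$ and $D'=D_{r',s'}$. Let $K^\natural$ be $K_{r,s}$ if $q>0$ and $\tilde K_{r,s}$ if $q<0$. For $d=1$, assume (9) for now.

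The Seiberg bounds for the target correlation $C=\langle O_{p+\chi}(t)\mathbf V\rangle$ imply those for $F_p$ and $F_{|q|}$. Apply the induction hypothesis with $O_{Q+\chi}(t+u)\mathbf V$ in place of $\mathbf V$. In the coordinates $(t,u)$, its operators $L_{-n}$ are exactly the $\hat L_{-n}$ of Section 3. Let $C_{\hat q}$ be the coefficient of $\mathbf W_{\hat q}$ in the expansion of $F_{|q|}$.

**The half-plane.** The hypothesis reads $\hat DF_p=K^\natural F_{|q|}$. Expand both sides by Corollary 10 and keep the powers of $u$ with exponent in $\nu_p+\mathbb Z$. This class contains $\nu_{\hat q}$, but neither $\nu_{-p}$ nor $\nu_{-\hat q}$. Proposition 5 gives
$$\kappa D'C=K^\natural C_{\hat q}.\tag{13}$$

**The sphere.** The same argument applied to $\hat DF_p=0$ gives $D'C=0$. Conjugation gives $\bar D'C=0$.

Let a dot denote the derivative in $\alpha=Q-p$. Differentiate the two level-two equations, as Lemma 7(c) allows. We find that $\dot F_p-\dot{\mathbf W}_pC-\dot{\mathbf W}_{-p}C_-$ is killed by $E_p$ and $\bar E_p$. By Lemma 6, there are distributions $C',C'_-$ with
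$$\dot F_p=\mathbf W_pC'+(\dot W_p\bar W_p+W_p\dot{\bar W}_p)C+\mathbf W_{-p}C'_-+\dot{\mathbf W}_{-p}C_- .$$
By (5), $\dot F_p-\chi\log|u|\,F_p=|u|^{2\nu_p}\partial_\alpha(\mathcal Z\Phi)$. Comparing leading terms and using Lemma 7(c) gives
$$C'=\partial_\alpha\langle V_\alpha(t)\mathbf V\rangle\big|_{\alpha=\alpha_{r',s'}}.$$

Now apply $\hat D\hat{\bar D}$. By Proposition 5,
$$\hat DW_pC=\kappa W_{\hat q}D'C=0,\qquad\hat{\bar D}\bar W_pC=\kappa\bar W_{\hat q}\bar D'C=0.$$
So the second term of $\dot F_p$ is annihilated. Keep the terms of $\hat D\hat{\bar D}\dot F_p=K^\natural F_{|q|}$ whose exponent of $u$ lies in $\nu_p+\mathbb Z$. We obtain
$$\kappa^2D'\bar D'C'=K^\natural C_{\hat q}.\tag{14}$$

**The right sides.** Since $b^2$ is irrational, $q\notin\{0,b\}$. Corollary 10 and Lemma 11 cover all remaining possibilities:

| $\chi$ | Range | $K^\natural C_{\hat q}$ | Lemma 11 |
|---|---|---|---|
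| $1/b$ | $q>0$ | $K_{r,s}\langle O_{q+1/b}\mathbf V\rangle$ | (i) |
| $1/b$ | $-b<q<0$ | $\tilde K_{r,s}R(-q)\langle O_{q+1/b}\mathbf V\rangle$ | (iv), (i) |
| $b$ | $q<0$ | $\tilde K_{r,s}\langle O_{b-q}\mathbf V\rangle$ | (ii) |
| $b$ | $0<q<b$ | $K_{r,s}R(q)\langle O_{b-q}\mathbf V\rangle$ | (iv), (ii) |
| $b$ | $b<q<1/b$ | $K_{r,s}S(q)\langle O_{q-b}\mathbf V\rangle$ | (iii) |

In every row, $K^\natural C_{\hat q}=\kappa^d\mathcal R_{r',s'}$. So (13) and (14) are the required identities.

**Removing (9).** For $d=1$, we have so far proved the identity when $\theta_R-\pi b\chi$ also lies in the strip $|\operatorname{Re}\theta|\le\pi/2$. For $\chi=b$, this includes an open set of values of $\theta_R$. For $\chi=1/b$, it is the line $\operatorname{Re}\theta_R=\pi/2$.

Pair both sides with a test function. By Lemma 7(a), they are holomorphic in $\theta_R$ in the open strip and continuous on its closure. The identity theorem, with Schwarz reflection in the second case, extends the identity to the whole strip.

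### Every pair is reached

Let $(r,s)\ne(1,1)$. Then $q_{r,s}\neq q_{1,1}=1/b-b$.

- If $q_{r,s}<q_{1,1}$, then $r\ge2$ and $q_{r-1,s}<1/b$.
- If $q_{r,s}>q_{1,1}$, then $s\ge2$ and $q_{r,s-1}>-b$.

In either case an allowed step leads to $(r,s)$. Induction on $r+s$ proves both theorems for irrational $b^2$.

### Rational $b^2$

Take $b_n\uparrow b$ with $b_n^2\notin\mathbb Q$. Keep the parameters $\theta$ and the weights in $\mathbf V$ fixed. The Seiberg bounds hold for large $n$.

By (A) and Lemma 7(a),(c), the left sides converge as distributions. If $rb^2\ne s$, the right sides converge by Lemma 7(a). If $rb^2=s$, then $q_n=q_{r,s}(b_n)\downarrow0$, and both $q_n\Gamma(b_nq_n)$ and $q_n\ell(b_nq_n)$ tend to $1/b$. Lemma 7(d) then gives the third form of $\mathcal R_{r,s}$. This proves Theorems 1 and 3. ∎

### Proof of Corollary 2

The constant in $\mathcal R_{r,s}$ is a nonzero multiple of $\Pi_{r,s}$ if $rb^2\le s$, and of $\tilde\Pi_{r,s}$ otherwise. Note that $|\operatorname{Re}(\pm\theta_L-\theta_R)|\le\pi$.

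The product $\Pi_{r,s}$ vanishes exactly when
$$\pm\theta_L-\theta_R=\pi(kb^2+l)$$
with $k\in J_r$ and $l\equiv s-1\pmod 2$. If $rb^2\le s$, this forces $|l|\le1+(r-1)b^2<s+1$, so $l\in J_s$.

Likewise, $\tilde\Pi_{r,s}$ vanishes exactly when the same relation holds with $l\in J_s$ and $k\equiv r-1\pmod2$. If $rb^2>s$, this forces $|k|b^2\le s<rb^2$, so $k\in J_r$.

In both cases the constant vanishes exactly under (2). For real $\mu_\partial$, the correlation or limit appearing in $\mathcal R_{r,s}$ is positive. This gives necessity. ∎
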